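# Parity and Majority with Unknown Broadcast Noise

Claude

*Autonomous unpublished manuscript*

## Abstract

In the noisy broadcast model, $n$ processors hold one bit each, and a receiver must compute a function of these bits from broadcasts that every listener hears with independent errors. Gallager showed in 1988 that $O(n\log\log n)$ broadcasts suffice for any function. Parity and majority have protocols with $O(n)$ broadcasts, but these protocols need the exact error probability. When only an upper bound on it is known, the best lower bound for these functions was the trivial $\Omega(n)$.

We show that in this case parity and majority need $\Theta(n\log\log n)$ broadcasts. This determines their complexity in the fault tolerance model of Newman and in the adversarial model of Feige and Kilian. The lower bound holds even if the error probabilities are fixed in advance, independently of the input, and are known to within $2^{-(\log n)^{0.99}}$. It extends to every function of linear average sensitivity.

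We also show that parity and majority have linear protocols if and only if the error probabilities are known to within $n^{-\Omega(1)}$.

## 1 Introduction

A broadcast is heard by many listeners, and independent errors cannot mislead all of them. El Gamal [7] asked how well a network can use this redundancy. Each of $n$ processors holds a bit. They broadcast one bit at a time, and each reception is flipped with probability $\varepsilon$. How many broadcasts are needed to compute the parity of the inputs?

Repetition gives $O(n\log n)$, and Gallager [10] improved this to $O(n\log\log n)$. Later, Kushilevitz and Mansour [13] computed majority with $O(n)$ broadcasts, and Goyal, Kindler and Saks [11] did the same for parity. These two protocols are statistical. Each listener estimates the number of ones to within about $\sqrt n$, and combining $n$ estimates gives the exact count. Even a slight bias in the noise spoils the count.

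It is more realistic to assume only that each error probability is *at most* $\varepsilon$. Feige and Kilian [8] and Newman [16] studied models of this kind. Gallager's protocol still works in them, and Newman found a linear protocol for OR. For parity and majority, the gap between $\Omega(n)$ and $O(n\log\log n)$ remained.

In this paper we close that gap. We also measure how accurately the noise must be known for a linear protocol to exist. Suppose all error probabilities lie in $[\varepsilon-\gamma,\varepsilon]$, and put
$$\Delta=\frac{\log n}{\log(1/\gamma)}.$$
Table 1 lists the bounds.

| Uncertainty $\gamma$ | Upper Bound | Lower Bound |
|---|---|---|
| $\gamma=0$ | $O(n)$ [11, 13] | $\Omega(n)$ |
| $0<\gamma\le\varepsilon/2$ | $O(n(1+\Delta))$ (new) | $\Omega(n\log(2+\Delta))$ (new) |
| $\gamma\ge 2^{-(\log n)^{0.99}}$ | $O(n\log\log n)$ [10] | $\Omega(n\log\log n)$ (new) |
| Models of [8] and [16] | $O(n\log\log n)$ [10] | $\Omega(n\log\log n)$ (new) |

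*Table 1: Broadcasts needed for parity and majority.*

Our lower bound resembles the swapping argument that Braverman, Mao and Peres [1] used for sorted top-$k$ with noisy comparisons. A cheap algorithm leaves many small changes of the input that alter the answer, and each of them changes the likelihood of the observations by a limited factor. The algorithm fails once the number of changes outweighs that factor. Our argument handles one-bit answers and any number of rounds.

### 1.1 Related Work

The closest work is [11], which proves that learning *all* $n$ bits takes $\Omega(n\log\log n)$ broadcasts. As noted in [2], it gives no such bound for a Boolean function. We use its way of turning a noisy protocol into a noiseless record. The fact that such a record says little about a typical coordinate also underlies its proof.

Dutta, Kanoria, Manjunath and Radhakrishnan [2] prove an $\Omega(n\log\log n)$ bound for parity in random planar networks, and [3] extends it to majority. Their proofs rely on each broadcast reaching only nearby processors. Other variants allow collisions [5], long interactive computations [6] or erasures [12]. For noisy decision trees see [9, 4].

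We use three standard tools: the level-one inequality (see [17]), the pinning lemma of Montanari [15] and of Raghavendra and Tan [18], and moment matching, as in the statistical lower bounds of [14]. We prove the versions we need.

## 2 Model and Preliminaries

Processor $i\in[n]$ holds a bit $x_i$. Processor $0$ is the receiver and has no input. A protocol of cost $T$ has a fixed sequence of speakers $s_1,\dots,s_T$. At step $t$, processor $s_t$ broadcasts a bit that depends on its input, the bits it has received, and public or private coins. Every other processor $j$ receives this bit XORed with a noise bit $e_{j,t}$. At the end the receiver gives an output.

The noise bits are independent. Their means, which we call *rates*, are fixed numbers in $[\varepsilon-\gamma,\varepsilon]$. Here $\varepsilon\in(0,1/2)$ is a constant and $\gamma\in[0,\varepsilon]$ is the *uncertainty*. The protocol knows $\varepsilon$ and $\gamma$ but not the rates. It *computes* $f$ if it outputs $f(x)$ with probability at least $2/3$ for every $x$ and every choice of rates.

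The case $\gamma=\varepsilon$ is the model of [16]. In the model of [8], errors occur at rate $\varepsilon$ and an adversary may cancel any of them. Cancelling at random produces any smaller rates, so our lower bounds apply there too.

We write $x^a$ for $x$ with coordinate $a$ flipped, and $x^{ab}$ for $(x^a)^b$. A Boolean function $f$ is **$\alpha$-sensitive** if there is a nonempty set $U\subseteq\{0,1\}^n$ such that each $z\in U$ has at least $\alpha n$ coordinates $a$ with $z^a\in U$ and $f(z^a)\ne f(z)$. The following functions are $\alpha$-sensitive.

- Parity, with $\alpha=1$.
- A symmetric function whose values at weights $w$ and $w+1$ differ, where $\alpha n\le w\le(1-\alpha)n$. Take $U$ to be these two layers. This includes majority.
- A function of average sensitivity at least $2\alpha n$, since a graph of average degree $2\alpha n$ has a subgraph of minimum degree at least $\alpha n$. This includes almost all functions, with $\alpha=1/5$.

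Norms of vectors and matrices are Euclidean. The product $u\cdot v=\sum_y u(y)v(y)$ is bilinear, also for complex vectors.

## 3 Main Results and Proof Overviews

This section states the results and explains the ideas. The full proofs are in the appendices.

### 3.1 The Lower Bound

**Theorem 1.** *Fix $\varepsilon\in(0,1/2)$ and $\alpha\in(0,1]$. For $0<\gamma\le\varepsilon/2$, every protocol that computes an $\alpha$-sensitive function with uncertainty $\gamma$ uses $\Omega(n\log(2+\Delta))$ broadcasts. This holds even if all listeners of a broadcast have the same rate.*

Together with Gallager's protocol (Appendix B.1), this gives tight bounds.

**Corollary 2.** *Parity, majority and all $\Omega(1)$-sensitive functions have complexity $\Theta(n\log\log n)$ when $\gamma\ge2^{-(\log n)^{0.99}}$. The same is true in the models of Newman and of Feige and Kilian.*

We compare an input $z$ with the input $z^a$, where $a$ is a random sensitive coordinate. If there are far fewer than $n\log\log n$ broadcasts, a typical flip changes the likelihood of the record by a factor $n^{o(1)}$, and there are $\Omega(n)$ flips to choose from.

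In [1] a count of this kind finishes the proof, because different swaps lead to different answers. Here all flips lead to the same answer, so we need the *average* of their likelihood ratios to be concentrated. With exactly known rates it need not be, as the linear protocols show. The next subsection explains why unknown rates help.

### 3.2 Warm-up: Low-Degree Tests

Fix an integer $R\ge1$. Let $\theta_0,\dots,\theta_R$ be equally spaced points from $\varepsilon-\gamma$ to $\varepsilon$, which we call the *grid*. Let $\ell_0,\dots,\ell_R$ be their Lagrange basis polynomials, and define
$$\kappa(\theta_i)=\sum_{i'=0}^R\ell_i(1-\theta_{i'}).$$
Then $|\kappa|\le K_0:=(R+1)(R/\gamma)^R$. If $\theta$ is a uniform grid point and $\varphi$ is a polynomial of degree at most $R$, interpolation gives
$$\mathbb E[\kappa(\theta)\varphi(\theta)]=\mathbb E[\varphi(1-\theta)].$$
For a vector $\rho$ and a set $D$ of coordinates, let $\rho^D$ be $\rho$ with $\rho_t$ replaced by $1-\rho_t$ for $t\in D$. Put $\kappa_D(\rho)=\prod_{t\in D}\kappa(\rho_t)$.

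**Lemma 3.** *Let $\varphi:[0,1]^n\to[0,1]$ be a polynomial of degree at most $R$ in each variable, and let $\rho$ have independent uniform grid coordinates. Then*
$$\Big|\frac1n\sum_a\mathbb E\,\varphi(\rho^{\{a\}})-\mathbb E\,\varphi(\rho)\Big|\le \frac{K_0}{\sqrt n}.$$

*Proof.* The difference equals $\mathbb E[(X-1)\varphi(\rho)]$ with $X=\frac1n\sum_a\kappa(\rho_a)$. This variable has mean $1$ and variance at most $K_0^2/n$. ∎

Suppose each processor $a$ broadcasts its input once, at rate $\rho_a$, and $R$ listeners pool what they hear. Their acceptance probability is a polynomial as in Lemma 3. Flipping $x_a$ has the same effect as replacing $\rho_a$ by $1-\rho_a$. So when $K_0\ll\sqrt n$ they cannot detect a random flip.

### 3.3 General Protocols

With $n$ listeners the degree is about $n$, and Lemma 3 gives nothing. However, a typical listener says very little about a typical coordinate $a$. As a result, the likelihood of the record grows slowly as a function of the rates of $a$, even at complex rates. Such a function can be extrapolated with a small $R$ (Lemma 12).

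The difficulty lies in the atypical coordinates. They are rare, but not rare enough to offset the size of $\kappa$. We damp them with a weight $g_a\in[0,1]$. This weight depends on the rates of every other processor $b$, and could therefore ruin the extrapolation in those rates.

To prevent this, we reveal the noise on the broadcasts of a random set of processors. After that, for almost all pairs $(a,b)$, the weight $g_a$ is very close to a slowly growing entire function of the rates of $b$. We can then extrapolate in the rates of $a$ and $b$ together. This bounds the $(a,b)$ term of the second moment by roughly the total probability of all records on input $z^{ab}$, which is $1$. The details are in Appendix A.

### 3.4 Small Uncertainty

**Theorem 4.** *For $0<\gamma\le\varepsilon/2$, the number of ones in the input can be computed with $O(n(1+\Delta))$ broadcasts.*

By Theorems 1 and 4, parity and majority have linear protocols exactly when $\gamma\le n^{-\Omega(1)}$. The protocol averages the estimates of all listeners, as in [11, 13]. The added step is an estimator whose bias falls to $\gamma^{\Omega(d)}$ after $O(d)$ repetitions. See Appendix B.2.

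## 4 Conclusion and Open Problems

Gallager's protocol is optimal for parity and majority when only an upper bound on the noise is known. Linear protocols need the noise to be known with polynomial accuracy. Two questions remain.

**Open Problem 1.** Determine the complexity of parity when $\Delta$ is unbounded but at most $(\log n)^{o(1)}$.

In this range it lies between $\Omega(n\log\Delta)$ and $O(n\min\{\Delta,\log\log n\})$.

**Open Problem 2.** Characterize the Boolean functions that have linear protocols when $\gamma=\varepsilon$.

A first case is the threshold function at weight $\sqrt n$, which lies between OR and majority.

## References

1. M. Braverman, J. Mao, Y. Peres. Sorted top-$k$ in rounds. COLT 2019.
2. C. Dutta, Y. Kanoria, D. Manjunath, J. Radhakrishnan. How hard is computing parity with noisy communications? arXiv:1502.02290.
3. C. Dutta, J. Radhakrishnan. A sampling technique of proving lower bounds for noisy computations. arXiv:1503.00321.
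4. Y. Gu, X. Li, Y. Xu. A unified lower bound on the noisy query complexity of Boolean functions. arXiv:2606.11448.
5. K. Efremenko, G. Kol, R. Saxena. Interactive coding over the noisy broadcast channel. STOC 2018.
6. K. Efremenko, G. Kol, D. Paramonov, R. Saxena. Tight bounds for general computation in noisy broadcast networks. FOCS 2021.
7. A. El Gamal. Problem presented in 1984. In *Open Problems in Communication and Computation*, Springer, 1987, 60–62.
8. U. Feige, J. Kilian. Finding OR in a noisy broadcast network. *Inform. Process. Lett.* 73, 2000.
9. U. Feige, P. Raghavan, D. Peleg, E. Upfal. Computing with noisy information. *SIAM J. Comput.* 23, 1994.
10. R. Gallager. Finding parity in a simple broadcast network. *IEEE Trans. Inform. Theory* 34, 1988.
11. N. Goyal, G. Kindler, M. Saks. Lower bounds for the noisy broadcast problem. *SIAM J. Comput.* 37, 2008.
12. O. Grossman, B. Haeupler, S. Mohanty. Algorithms for noisy broadcast under erasures. arXiv:1808.00838.
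13. E. Kushilevitz, Y. Mansour. Computation in noisy radio networks. *SIAM J. Discrete Math.* 19, 2005.
14. O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 1999.
15. A. Montanari. Estimating random variables from random sparse observations. *European Trans. Telecomm.* 19, 2008.
16. I. Newman. Computing in fault tolerant broadcast networks and noisy decision trees. *Random Structures Algorithms* 34, 2009.
17. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
18. P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA 2012.

## Appendix A. The Lower Bound

Section A.1 defines a random variable $X$. Section A.2 deduces Theorem 1 from two bounds on its moments, which are proved in Sections A.3 and A.4.

### A.1 Setup

Let $f$ be $\alpha$-sensitive with set $U$, and consider a protocol of cost $T$ that computes $f$. Put
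$$\beta=\max(1,T/n),\qquad k=\lceil4\beta/\alpha\rceil,\qquad\Lambda=(8/\varepsilon)^k.$$
We write $Y\lesssim Z$ if $Y\le\Lambda^{C}Z$ for an absolute constant $C$. Note that $2^k$, $k$ and $1/\alpha$ are all at most $\Lambda$.

Call a processor in $[n]$ *light* if it speaks at most $k$ times. At most $\alpha n/4$ processors are not light. Add dummy broadcasts so that each light processor speaks exactly $k$ times. There are now at most $2kn$ steps.

The $k$ steps of a light processor $a$ form its *block*. Step $t$ will have rate $\rho_t$ for all listeners. We write $e_j=(e_{j,t})_t$, including unused noise bits at the steps where $j$ speaks. The restrictions to the block of $a$ are $e_j[a]$ and $\rho[a]$. For any complex vector $\zeta$, put $\mu_\zeta(y)=\prod_t\zeta_t^{y_t}(1-\zeta_t)^{1-y_t}$. Thus $e_j$ has law $\mu_\rho$.

We condition on the coins of the protocol and omit them from the notation. Every estimate is uniform in the coins. We average over them when we use correctness.

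**Histories.** Following [11], let $m_t^0$ and $m_t^1$ be the bits that $s_t$ would broadcast with input $0$ and with input $1$, given what it has actually received. For the receiver the two bits agree. The *record* consists of all these pairs and the output. If processor $j$ contributes $b_j$ bits to it, then $\sum_j(b_j+1)\lesssim n$.

Order the light processors at random. Choose $q$ uniformly from $\{0,\dots,q_0-1\}$, where $q_0=\lceil\alpha n/4\rceil$. Let $Q$ be the first $q$ light processors, which we call *pinned*, and let $B$ be the remaining light processors. Then $|B|\ge n-\alpha n/2$. The *history* $h$ consists of the record and of $e_j[i]$ for all $j$ and all $i\in Q$.

Fix $Q$, $x$ and $h$. These determine every broadcast bit. Let $G_j$ be the set of values of $e_j$ that agree with the pinned blocks in $h$ and for which processor $j$, hearing these broadcasts through $e_j$, produces its entries in the record. By induction on the steps, the history equals $h$ exactly when $e_j\in G_j$ for all $j$. So its probability is
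$$p(h\mid x,\rho)=\prod_{j=0}^n\mu_\rho(G_j),$$
and the $e_j$ are independent given $x,\rho,h$. This formula is a polynomial in $\rho$, and we also evaluate it at complex points. We consider only histories for which every $G_j$ is nonempty.

For $a\in B$, let $D_a=\{t:s_t=a,\ m_t^0\ne m_t^1\}$. This set is determined by $h$. Flipping $x_a$ flips exactly the broadcasts in $D_a$, so it translates every $G_j$ by the indicator vector of $D_a$. Hence, for distinct $a,b\in B$,
$$p(h\mid x^a,\rho)=p(h\mid x,\rho^{D_a}),\qquad p(h\mid x^{ab},\rho)=p(h\mid x,\rho^{D_a\cup D_b}).\tag{1}$$

**Weights.** For $a\in B$, let $u_{j,a}\in\mathbb R^{\{0,1\}^k}$ be the law of $e_j[a]$ under $\mu_\rho(\cdot\mid G_j)$, minus its unconditional law $\mu_{\rho[a]}$. Let $\bar u_{j,a}$ be the same vector computed after replacing $\rho[a]$ by $(\frac12,\dots,\frac12)$. Define
$$F_a=\sum_j\|\bar u_{j,a}\|^2,\qquad A_a=\sum_j\bar u_{j,a},\qquad g_a=\exp\Big(-\frac{F_a^4}{M^4}-\frac{\|A_a\|^2}{M^2}\Big).$$
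For fixed $h$, the weight $g_a$ does not depend on $\rho[a]$. It does not depend on $x_a$ either, since flipping $x_a$ applies one permutation to the coordinates of all the $\bar u_{j,a}$.

We use three parameters $M,W,R\ge1$. Each is $\lesssim1$, and they are chosen in this order. The proofs below specify $M$ and $W$, independently of $R$. The grid parameter $R$ is then chosen so that
$$9^k(R+1)^{2k}\,2^{-R}e^W\le0.01.\tag{2}$$
Put $K=K_0^k$. Then $\ln K\lesssim\ln(1/\gamma)$.

**The experiment.** Choose $Q$ as above, $z$ uniformly from $U$, and each $\rho_t$ uniformly from the grid, all independently. Run the protocol on $z$ to get $h$. Let
$$S=\{a\in B:z^a\in U,\ f(z^a)\ne f(z)\},$$
so that $|S|\ge\alpha n/2$. Define
$$X_a=g_a\,\kappa_{D_a}(\rho),\qquad X=\frac1{|S|}\sum_{a\in S}X_a.$$
These variables may be negative, and $|X_a|\le K$. Let $\mathcal E$ be the event that the output differs from $f(z)$.

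### A.2 Proof of Theorem 1

In the next two lemmas, $n$ is larger than an absolute constant.

**Lemma 5.** $\mathbb E[X\mathbf 1_{\mathcal E}]\ge 2/3-0.02$.

**Lemma 6.** $\mathbb E[X^2]\le1.01+\Lambda^{O(1)}K^2n^{-1/8}$.

*Proof of Theorem 1.* Suppose that $\Delta\ge\Lambda^{C_0}$ for a sufficiently large absolute constant $C_0$. Since $\ln K\lesssim(\ln n)/\Delta$, we have $K\le n^{1/40}$. Also $\ln n\ge\Delta\ge\Lambda^{C_0}$. So Lemma 6 gives $\mathbb E X^2\le1.02$. By correctness, $\Pr[\mathcal E]\le1/3$. Lemma 5 and the Cauchy–Schwarz inequality now give
$$0.64<\mathbb E[X\mathbf 1_{\mathcal E}]\le\sqrt{1.02/3}<0.59,$$
a contradiction.

Thus $\Delta<\Lambda^{C_0}$. Since $k\le5\beta/\alpha$ and $\beta\ge1$, it follows that $\beta=\Omega(\log(2+\Delta))$. Every processor on which $f$ depends must speak, so $T\ge\alpha n$. Therefore $T\ge\alpha\beta n$. ∎

### A.3 One Flip

Let $\xi_{j,a}$ be the indicator vector of $e_j[a]$ minus $\mu_{\rho[a]}$. Given $Q,x,\rho$, these vectors are independent with mean zero, and $u_{j,a}=\mathbb E[\xi_{j,a}\mid h]$. Also $\|\xi_{j,a}\|^2\le2$. Put
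$$V_a=\sum_j\|u_{j,a}\|^2,\qquad N_a=V_a+\Big\|\sum_ju_{j,a}\Big\|.$$

**Lemma 7.** *Fix $x$, $\rho$ and any set $Q$ of pinned processors. For every $j$ and for $i=1,2$,*
$$\mathbb E\Big(\sum_{a\in B}\|u_{j,a}\|^2\Big)^i\lesssim(b_j+1)^i.$$
*Moreover, $\sum_{a\in B}\mathbb E N_a\lesssim n$.*

*Proof.* Condition on the pinned blocks, and let $e^{-H_j}$ be the conditional measure of $G_j$.

Fix $y\in\{0,1\}^k$ and a unit vector $(\lambda_a)_{a\in B}$. By Hoeffding's lemma, $Z=\sum_a\lambda_a\xi_{j,a}(y)$ satisfies $\mathbb Ee^{sZ}\le e^{s^2/8}$. Jensen's inequality gives $s\,\mathbb E[Z\mid G_j]\le H_j+s^2/8$. Optimizing over $s$ and $\lambda$ gives $\sum_au_{j,a}(y)^2\le H_j/2$. Hence $\sum_a\|u_{j,a}\|^2\le2^kH_j$.

Now also fix the noise of all processors other than $j$. The record is then determined by the $b_j$ bits that $j$ contributes. So it takes at most $2^{b_j}$ values, and each has probability at most the corresponding $e^{-H_j}$. Thus $\Pr[H_j>b_j+s]\le e^{-s}$ for $s\ge0$, which proves the first claim.

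For $j\ne j'$, conditional independence gives $\mathbb E[u_{j,a}\cdot u_{j',a}]=\mathbb E[\xi_{j,a}\cdot\xi_{j',a}]=0$. So $\mathbb E\|\sum_ju_{j,a}\|^2=\mathbb EV_a$, and $\mathbb EN_a\le1+2\,\mathbb EV_a$. Sum over $a$ and apply the first claim. ∎

**Lemma 8.** *Let $\mu=\mu_{\rho[a]}$, with $\rho[a]$ on the grid. There are a map $\Psi$ and a linear map $L$, depending only on $\mu$, such that $\bar u_{j,a}=\Psi(u_{j,a})$, $\Psi(0)=0$, $\|L\|\lesssim1$, and*
$$\|\Psi(u+\delta)-\Psi(u)-L\delta\|\lesssim\|\delta\|(\|u\|+\|\delta\|)\tag{3}$$
*whenever $\mu+u$ and $\mu+u+\delta$ are probability vectors. Moreover,*
$$F_a\lesssim V_a\lesssim F_a,\qquad N_a\lesssim F_a+\|A_a\|\lesssim N_a.\tag{4}$$

*Proof.* Let $\bar\mu$ be the uniform distribution on $\{0,1\}^k$, and let $\bar r=\bar\mu/\mu$ coordinatewise. Its entries lie in $[1/\Lambda,\Lambda]$. Changing the law of the block from $\mu$ to $\bar\mu$ multiplies the conditional law by $\bar r$ and renormalizes it. So
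$$\Psi(u)=\frac{Lu}{1+\bar r\cdot u},\qquad (Lu)(y)=\bar r(y)u(y)-(\bar r\cdot u)\bar\mu(y).$$
The denominator equals $\bar r\cdot(\mu+u)\ge1/\Lambda$, and (3) follows by subtraction.

In particular, $\|\Psi(u)\|\lesssim\|u\|$ and $\|\Psi(u)-Lu\|\lesssim\|u\|^2$. Summing over $j$ gives $F_a\lesssim V_a$ and $\|A_a\|\lesssim N_a$. The inverse of $\Psi$ has the same form with $\mu$ and $\bar\mu$ exchanged, which gives the reverse inequalities. ∎

We will also use the following bound for complex numbers $\sigma_j$. It follows from $|1+\sigma|^2=1+2\operatorname{Re}\sigma+|\sigma|^2$.
$$\Big|\prod_j(1+\sigma_j)\Big|\le\exp\Big(\Big|\sum_j\sigma_j\Big|+\frac12\sum_j|\sigma_j|^2\Big).\tag{5}$$

*Proof of Lemma 5.* Fix $Q,z,h$, a processor $a\in B$, and the rates outside its block. Then $g_a$ is a constant. Let $\varphi(\zeta)$ be $g_a\,p(h\mid z,\rho)$ with $\rho[a]$ replaced by $\zeta\in\mathbb C^k$.

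Take any grid value of $\rho[a]$, and put $r=\mu_\zeta/\mu_{\rho[a]}$. If all $|\zeta_t|\le3$, the entries of $r$ have modulus at most $\Lambda$. By (4) and (5),
$$\frac{|\varphi(\zeta)|}{p(h\mid z,\rho)}=g_a\Big|\prod_j(1+r\cdot u_{j,a})\Big|\le\exp\Big(\Lambda^{O(1)}(F_a+\|A_a\|)-\frac{F_a^4}{M^4}-\frac{\|A_a\|^2}{M^2}\Big).$$
Since $M\lesssim1$, this is at most $e^W$ for a suitable $W\lesssim1$, whatever the values of $F_a$ and $A_a$. Lemma 12, (1) and (2) give
$$\mathbb E_{\rho[a]}\big[X_a\,p(h\mid z,\rho)\big]\ge\mathbb E_{\rho[a]}\big[g_a\,p(h\mid z^a,\rho)\big]-0.01\,\mathbb E_{\rho[a]}\,p(h\mid z,\rho).$$

Sum over the histories whose output differs from $f(z)$, and average over everything else. For $a\in S$ that output is correct on $z^a$, so it has probability at least $2/3$ on $z^a$. Recall that $g_a$ is the same for $z$ and $z^a$. We obtain
$$\mathbb E[X\mathbf 1_{\mathcal E}]\ge\frac23-0.01-\mathbb E_{Q,z}\frac1{|S|}\sum_{a\in S}\mathbb E[1-g_a\mid Q,\text{ input }z^a].$$
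The map $(z,a)\mapsto(z^a,a)$ is injective into $U\times B$. So the last term is at most
$$\frac2{\alpha n}\,\mathbb E_Q\,\mathbb E_{x\in U}\sum_{a\in B}\mathbb E[1-g_a\mid Q,\text{ input }x].$$
We have $1-g_a\le(F_a+\|A_a\|)/M$. By (4) and Lemma 7, the last display is $\lesssim1/M$, with a constant that does not depend on $M$, $W$ or $R$. Choose $M\lesssim1$ so that it is at most $0.01$. ∎

### A.4 Two Flips

For distinct $a,b\in B$, write $u_j=u_{j,a}$ and $v_j=u_{j,b}$. Given $Q,z,\rho$, define
$$c_j=\mathbb E[\xi_{j,a}\xi_{j,b}^{\mathsf T}\mid h]-u_jv_j^{\mathsf T},\qquad\Gamma=\sum_jc_j.$$
The matrix $c_j$ is the conditional joint law of $e_j[a]$ and $e_j[b]$, minus the product of its marginals. Its rows and columns sum to zero. Call $(a,b)$ **regular** at $(Q,z,\rho,h)$ if
$$\sum_j\|c_j\|^2\le n^{-1/2},\qquad V_a+V_b\le n^{1/4},\qquad\|\Gamma\|\le1+V_a+V_b.$$

**Lemma 9.** *In the experiment, a uniformly random pair of distinct elements of $B$ is irregular with probability $\lesssim n^{-1/4}$.*

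*Proof.* We treat the three conditions in order.

*First condition.* Let $a$ be the last light processor in the random order. For $0\le q\le q_0$, let $\Phi_q$ be the expectation of $V_a$ when the first $q$ light processors are pinned. Given the pinned set, $a$ is uniform among at least $n/3$ processors. So $\Phi_q\lesssim1$ by Lemma 7.

Let $b$ be processor number $q+1$ in the order, and let $u_j^+$ be the value of $u_j$ after $b$ is pinned as well. Conditional expectations form a martingale, so
$$\Phi_{q+1}-\Phi_q=\mathbb E\sum_j\|u_j^+-u_j\|^2.$$
Pinning $b$ reveals $\xi_{j,b}$, so $c_j=\mathbb E[(u_j^+-u_j)\xi_{j,b}^{\mathsf T}\mid h]$. Hence $\|c_j\|^2\le2\,\mathbb E[\|u_j^+-u_j\|^2\mid h]$. The pair $(a,b)$ is uniform in $B$. Averaging over $q$ gives
$$\mathbb E\sum_j\|c_j\|^2\le2\Phi_{q_0}/q_0\lesssim1/n.\tag{6}$$
By Markov's inequality, the first condition fails with probability $\lesssim n^{-1/2}$.

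*Second condition.* By Lemma 7 and Markov's inequality, it fails with probability $\lesssim n^{-1/4}$.

*Third condition.* Let $J=\{j:b_j+1>\sqrt n\}$, so that $|J|\lesssim\sqrt n$. Put $w_j=c_j+u_jv_j^{\mathsf T}$. Then
$$\Gamma=\sum_{j\in J}c_j+\sum_{j\notin J}w_j-\sum_{j\notin J}u_jv_j^{\mathsf T}.$$
The last sum has norm at most $V_a+V_b$. By (6) and Cauchy–Schwarz, the first sum has expected squared norm $\lesssim n^{-1/2}$.

Each $w_j$ is the conditional expectation of $\xi_{j,a}\xi_{j,b}^{\mathsf T}$, which has mean zero. As in Lemma 7, different $w_j$ are therefore orthogonal in expectation. By (6) and the case $i=2$ of Lemma 7,
$$\mathbb E\Big\|\sum_{j\notin J}w_j\Big\|^2=\sum_{j\notin J}\mathbb E\|w_j\|^2\lesssim\frac1n+\sum_{j\notin J}\frac{(b_j+1)^2}{n^2}\lesssim n^{-1/2}.$$
So the third condition fails with probability $\lesssim n^{-1/2}$. ∎

**Lemma 10.** *Fix $Q,z,h$, distinct $a,b\in B$, and the rates outside their blocks. Let $\mathbb E'$ denote the average over grid values of $\rho[a]$ and $\rho[b]$. If $(a,b)$ is regular for at least one of these values, then*
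$$\mathbb E'\big[X_aX_b\,p(h\mid z,\rho)\big]\le\mathbb E'p(h\mid z^{ab},\rho)+\big(0.01+\Lambda^{O(1)}K^2n^{-1/8}\big)\,\mathbb E'p(h\mid z,\rho).$$

*Proof.* Let $\rho^\circ$ be a grid point at which the pair is regular. The quantities $u_j,v_j,c_j,\Gamma,F_a,F_b,A_a,A_b$ below are taken at $\rho^\circ$. Let $L_a,L_b$ be the linear maps of Lemma 8 at this point. For $\zeta,\zeta'\in\mathbb C^k$, put
$$r=\mu_\zeta/\mu_{\rho^\circ[a]},\qquad r'=\mu_{\zeta'}/\mu_{\rho^\circ[b]}.$$
Let $p(\zeta,\zeta')$ be the likelihood of $h$ with these rates in the two blocks, and let $p^\circ=p(h\mid z,\rho^\circ)$. Then
$$p(\zeta,\zeta')=p^\circ\prod_j\big[(1+r\cdot u_j)(1+r'\cdot v_j)+r^{\mathsf T}c_jr'\big].\tag{7}$$
Put $\tilde A_a=A_a+L_a\Gamma r'$ and $\tilde A_b=A_b+L_b\Gamma^{\mathsf T}r$. Define
$$\tilde g_a=\exp\Big(-\frac{F_a^4}{M^4}-\frac{\tilde A_a\cdot\tilde A_a}{M^2}\Big),$$
and define $\tilde g_b$ in the same way. These are entire functions of $(\zeta,\zeta')$, with values in $[0,1]$ at real points. Let $\varphi=\tilde g_a\tilde g_b\,p$.

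*Step 1: on the grid, $\tilde g_a$ is close to $g_a$.* Let $(\zeta,\zeta')$ be a grid point. Since $g_a$ does not depend on $\zeta$, we may compute it with block $a$ kept at $\rho^\circ[a]$. Moving block $b$ to $\zeta'$ changes $u_j$ to $u_j+\delta_j$, where
$$\delta_j=\frac{c_jr'}{1+r'\cdot v_j}.$$
The denominator is a weighted average of entries of $r'$, so it is at least $1/\Lambda$. Thus $\|\delta_j\|\lesssim\|c_j\|$ and $\|\delta_j-c_jr'\|\lesssim\|c_j\|\|v_j\|$. By (3), the vector $\bar u_{j,a}$ changes by $L_ac_jr'$ plus an error of norm $\lesssim\eta_j$, where
$$\eta_j=\|c_j\|\big(\|u_j\|+\|v_j\|+\|c_j\|\big).$$
The whole change has norm $\lesssim\|c_j\|$, so $\|\bar u_{j,a}\|^2$ changes by $\lesssim\eta_j$.

By regularity and Cauchy–Schwarz, $\sum_j\eta_j\lesssim n^{-1/8}$. Hence the two quantities that define $g_a$ at $(\zeta,\zeta')$ differ from $F_a$ and $\tilde A_a$ by $\lesssim n^{-1/8}$. The weight is an $O(1)$-Lipschitz function of them, so $|g_a-\tilde g_a|\lesssim n^{-1/8}$. The same holds for $b$. With $D=D_a\cup D_b$, we get
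$$\mathbb E'[X_aX_b\,p]\le\mathbb E'[\kappa_D\,\varphi]+\Lambda^{O(1)}K^2n^{-1/8}\,\mathbb E'p.\tag{8}$$

*Step 2: $\varphi$ grows slowly.* Suppose all coordinates of $\zeta$ and $\zeta'$ have modulus at most $3$. Put $F=1+F_a+F_b$. Regularity and (4) give $\|\Gamma\|\lesssim F$ and $\sum_j\|c_j\|^2\le1$. Applying (5) to (7), and using (4) again, gives
$$|p(\zeta,\zeta')|\le p^\circ\exp\big(\Lambda^{O(1)}(F+\|A_a\|+\|A_b\|)\big).$$
For real $A$ and complex $s$, we have $\operatorname{Re}\,(A+s)\cdot(A+s)\ge\|A\|^2/2-\|s\|^2$. We use this with $s=L_a\Gamma r'$ and with $s=L_b\Gamma^{\mathsf T}r$, both of norm $\lesssim F$. It gives
$$|\varphi|\le p^\circ\exp\Big(\Lambda^{O(1)}\big(F^2+\|A_a\|+\|A_b\|\big)-\frac{F_a^4+F_b^4}{M^4}-\frac{\|A_a\|^2+\|A_b\|^2}{2M^2}\Big).$$
The negative terms have higher degree than the corresponding positive terms, and $M\lesssim1$. So $|\varphi|\le e^Wp^\circ$ for a suitable $W\lesssim1$. We take $W$ large enough for this bound and for the one in the proof of Lemma 5.

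*Step 3: extrapolation.* The two blocks have $(R+1)^{2k}$ grid values, so $p^\circ\le(R+1)^{2k}\,\mathbb E'p$. Lemma 12 and (2) give
$$\mathbb E'[\kappa_D\,\varphi]\le\mathbb E'\varphi(\rho^D)+0.01\,\mathbb E'p.$$
The point $\rho^D$ is real, so $\varphi(\rho^D)\le p(h\mid z,\rho^D)$. By (1), this equals $p(h\mid z^{ab},\rho)$. Together with (8), this proves the lemma. ∎

*Proof of Lemma 6.* If the hypothesis of Lemma 10 fails, the pair is irregular at every grid value of the two blocks. In that case
$$\mathbb E'[X_aX_b\,p]\le K^2\,\mathbb E'[p\,\mathbf 1_{\text{irregular}}].$$
Combine the two cases, sum over $h$, and average over the other rates. Since $\sum_hp(h\mid z^{ab},\rho)=1$, for fixed $Q,z$ and distinct $a,b\in B$ we get
$$\mathbb E[X_aX_b]\le1.01+\Lambda^{O(1)}K^2n^{-1/8}+K^2\Pr[(a,b)\text{ is irregular}].$$
Now average over $a,b\in S$ and over $Q,z$. Since $|S|\ge\alpha n/2$, Lemma 9 shows that the last term contributes $\lesssim K^2n^{-1/4}$. The terms with $a=b$ contribute at most $K^2/|S|\lesssim K^2/n$. ∎

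## Appendix B. Protocols

### B.1 Gallager's Protocol

We recall why the bound of [10] needs only an upper bound on the noise. Cover the processors by groups of size $m=\lceil\log_2n\rceil$, with each processor in at most two groups. Fix a binary code that maps $m$ bits to $m$ segments of equal constant length and has relative distance at least $1/4$. Let $\eta>0$ be a small constant.

Each processor repeats its input $O(\log\log n)$ times. By taking majorities, each member of a group learns the group's string except with probability $\eta$. The $i$-th member encodes its estimate and broadcasts the $i$-th segment $O(1)$ times, so that the receiver gets it except with probability $\eta$.

These failure events can be defined by the numbers of errors at rate $\varepsilon$, before any error is cancelled. They are then independent for different members of a group. The probability that at least $m/8$ segments are wrong is at most $2^m(2\eta)^{m/8}\le n^{-2}$. So the receiver decodes every group with high probability, in all the models considered here.

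### B.2 Proof of Theorem 4

We may assume that $n$ is large.

**Lemma 11.** *With $O(1+\Delta)$ broadcasts, a processor can send a bit $x$ so that each listener obtains a real number $Z$ with $|\mathbb EZ-x|\le n^{-2}$ and $\mathbb E|Z-x|^3\le1$. Given the bits sent, these numbers are independent across listeners and transmissions.*

*Proof.* Choose an odd constant $l$ such that the majority of $l$ copies at rate $\varepsilon$ is wrong with probability $\varepsilon_1\le10^{-4}$. At the actual rates this probability lies in $[\varepsilon_1-l\gamma,\varepsilon_1]$. If $\gamma>(100l)^{-2}$, then $\Delta=\Omega(\log n)$, and the majority of $O(\log n)$ copies has the required properties.

Otherwise, let $d$ be the least odd integer with $d\ge8\Delta$, and broadcast the bit $ld$ times. A listener forms $d$ majorities $y_1,\dots,y_d$, puts $\hat y_t=(y_t-\varepsilon_1)/(1-2\varepsilon_1)$, and computes
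$$Z=\sum_{I\subseteq[d],\ |I|>d/2}\ \prod_{t\in I}\hat y_t\prod_{t\notin I}(1-\hat y_t).$$
Complementing every $y_t$ replaces $Z$ by $1-Z$, so it suffices to consider $x=0$. Then $|\mathbb E\hat y_t|\le2l\gamma\le\sqrt\gamma/50$. The $L^3$ norms of $\hat y_t$ and $1-\hat y_t$ are at most $0.05$ and $2$. By independence and the triangle inequality,
$$\|Z\|_{L^3}\le(8\cdot0.05)^{d/2}\le1,\qquad|\mathbb EZ|\le(8\sqrt\gamma/50)^{d/2}\le\gamma^{d/4}\le n^{-2}.\qquad∎$$

*Proof of Theorem 4.* Let $w$ be the number of ones, and put $\lambda=1/(4\sqrt n)$. Every processor sends its input by Lemma 11. Processor $j$ adds its $n$ estimates, using its own bit exactly, to get a number $S_j$.

For one estimate $Z$ of a bit $x$, the number $\mathbb Ee^{\mathrm i\lambda(Z-x)}$ has real part at least $1-\lambda^2/2$. Its imaginary part has absolute value at most $\lambda n^{-2}+\lambda^3/6$. Multiplying $n$ such factors shows that $\mathbb Ee^{\mathrm i\lambda S_j}$ has modulus at least $31/32$ and argument within $\lambda/10$ of $\lambda w$. Therefore
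$$\chi=\frac1n\sum_{j=1}^n\mathbb Ee^{\mathrm i\lambda S_j}$$
has modulus at least $1/2$ and argument within $\lambda/10$ of $\lambda w$.

Next, processor $j$ draws two bits with means $(1+\cos\lambda S_j)/2$ and $(1+\sin\lambda S_j)/2$, and sends them by Lemma 11. The $S_j$ are independent. So the receiver obtains an estimate of $\chi$ with bias $O(n^{-2})$ and variance $O(1/n)$. After averaging a constant number of independent runs, the error is at most $\lambda/20$ with probability at least $0.9$. If the runs have different rates, we replace $\chi$ by its average over the runs, which satisfies the same bounds.

The argument of this estimate gives $w$ modulo $2\pi/\lambda=8\pi\sqrt n$, with error at most $0.3$. By Chebyshev's inequality, the receiver's own sum $S_0$ is within $10\sqrt n$ of $w$ with probability at least $0.98$. The receiver takes the representative closest to $S_0$ and rounds it. The result is $w$ with probability greater than $2/3$. ∎

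## Appendix C. Extrapolating Entire Functions

We use the grid and the function $\kappa$ of Section 3.2. The error in the next lemma does not depend on the width of the grid.

**Lemma 12.** *Let $\varphi$ be an entire function on $\mathbb C^d$ such that $|\varphi(\zeta)|\le H$ whenever all $|\zeta_t|\le3$. Let $\rho$ have independent uniform grid coordinates. Then for every $D\subseteq[d]$,*
$$\big|\mathbb E[\kappa_D(\rho)\varphi(\rho)]-\mathbb E\,\varphi(\rho^D)\big|\le3^d\,2^{-R}H.$$

*Proof.* Let $I\varphi$ be obtained by interpolating $\varphi$ on the grid in each variable of $D$. By the definition of $\kappa$,
$$\mathbb E[\kappa_D(\rho)\varphi(\rho)]=\mathbb E\,(I\varphi)(\rho^D).$$
So it suffices to bound $|I\varphi-\varphi|$ on $[0,1]^d$.

Put $\omega(s)=\prod_{i=0}^R(s-\theta_i)$. In one variable, Hermite's interpolation formula states that
$$(I\varphi)(s)=\frac1{2\pi\mathrm i}\oint_{|\zeta|=3}\Big(1-\frac{\omega(s)}{\omega(\zeta)}\Big)\frac{\varphi(\zeta)}{\zeta-s}\,d\zeta.$$
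For $s\in[0,1]$ and $|\zeta|=3$, we have $|\zeta-s|\ge2$ and $|\omega(s)/\omega(\zeta)|\le2^{-R}$. Apply the formula in each variable of $D$, and subtract Cauchy's formula for $\varphi$. The difference is at most
$$(3/2)^d\big((1+2^{-R})^d-1\big)H\le3^d\,2^{-R}H.\qquad∎$$
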